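\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\sN}{\mathsf N}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Non-integrable Ising models in rough domains:\\
spin and energy correlations without lattice symmetries}
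\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 2D Ising model perturbed by a weak, even, translation invariant
interaction of finite range. No reflection or rotation symmetry is assumed. We
prove that, at an analytic critical temperature, the truncated spin and energy
correlations agree with those of a solvable critical model on the triangular
lattice, up to multiplicative constants and a remainder that is smaller by a
power of the distance. The bound holds with free or plus boundary conditions, in
multiply connected domains with no boundary regularity, and on cylinders and
tori. Conformal covariance of the spin correlations follows, after a linear
change of coordinates. The new ingredients are an operator product expansion for
arbitrary bounded functions of the spins, a proof that rough boundaries are
irrelevant, and the control of the two marginal couplings that appear when there
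is no symmetry.
\end{abstract}

\tableofcontents

\section{Introduction}

A weak, even, short range perturbation of the critical 2D Ising model is expected
to have only three effects on the scaling limit. It shifts the critical
temperature, renormalizes the fields, and changes the coordinates by a linear
map. Antinucci, Giuliani and Greenblatt proved this for the energy correlations
in a cylinder with free boundary, with a power law bound on the remainder
\cite[Theorem 1.1]{AGG22}, \cite{AGG23}. In this article we extend their theorem
to spin correlations, to general domains and to interactions without symmetries.

We first fix the setting. Let $\mathbb S$ be $\Z^2$ or a cylinder
$\Z_{L_1}\times\Z$. Distances are taken in the maximum norm, $B(x,r)$ is the
closed box of center $x$ and radius $r$, and $B_r=B(0,r)$. For a finite
$\Lambda\subset\mathbb S$ we consider
\begin{equation}\label{H}
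H_\Lambda(\sigma)=-\sum_{l=1}^2J_l\sum_z\sigma_z\sigma_{z+\hat e_l}
-\lambda\sum_YV(Y)\sigma_Y ,\qquad \sigma_Y=\prod_{z\in Y}\sigma_z .
\end{equation}
Here $J_1,J_2>0$, and $V$ is real, translation invariant and supported on sets of
even cardinality and diameter less than $r_0$, with $r_0\ge2$. With \emph{plus}
boundary conditions, the spins in $\Lambda^c=\mathbb S\setminus\Lambda$ equal $+1$
and all terms meeting $\Lambda$ are kept. With \emph{free} boundary conditions, a
term $\sigma_Y$ is kept if $Y$ lies in one connected component of
$\Lambda\cap B(y,r_0)$, where $y$ is the lexicographically first point of $Y$.
This rule prevents the interaction from coupling the two sides of a slit. In a
straight cylinder $\Z_{L_1}\times[1,L_2]$ it keeps every $Y\subset\Lambda$. The
energy observable of an edge $e=\{z,z'\}$ is $\epsilon_e=\sigma_z\sigma_{z'}$.

The \emph{holes} are the connected components of $\Lambda^c$, including the
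unbounded ones. In the free case, diagonal neighbors count as connected. For
$N\ge10r_0$ we call $\Lambda$ an \emph{$(N,M)$-domain} if:
\begin{itemize}
\item $\Lambda$ is covered by $M$ boxes of radius $N$, and the periods of
$\mathbb S$ have length at least $N$;
\item every hole has diameter at least $N$;
\item in the free case, distinct holes are at distance at least $N$.
\end{itemize}
We also allow $\Lambda=\mathbb S$ to be a torus. Nothing is assumed about the
shape of the holes.

The reference model is defined as follows. Choose $\varsigma=\pm1$ and put
$v_1=\hat e_1$, $v_2=\hat e_2$, $v_3=\hat e_1+\varsigma\hat e_2$. For
$\bK=(K_1,K_2,K_3)$, the weight $\exp\sum_{i,z}K_i\sigma_z\sigma_{z+v_i}$, with the
same boundary conventions, defines an Ising model on the triangular lattice. We
write $\av{\cdot}_{\bK;\Lambda}$ for its expectation and set
\[
Q(\bK)=\sum_{i=1}^3\sinh(2K_i)\,v_iv_i^T .
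\]
We call $\bK$ \emph{critical} if $\det Q(\bK)=1$. Let $\bK^0=\beta_0(J_1,J_2,0)$
be the critical point of \eqref{H} at $\lambda=0$.

Let $\cO_1,\dots,\cO_k$ be spins or energies, located at $p_1,\dots,p_k$. Let $d$
be the minimum of $N$, of the mutual distances of these points, and of their
distances from $\Lambda^c$; if this minimum is $0$, put $d=1$. Let
$\delta=\max\{d,\min\{N,\operatorname{diam}\{p_i\}\}\}$. Our main result is the
following.

\begin{theorem}\label{main}
Fix $J_1,J_2,V,\varsigma$ and $\theta\in(0,1)$. There exist $\lambda_0,C>0$ and
real analytic functions $\beta_c,\bK^*,Z_\sigma,Z_1,Z_2$ of
$|\lambda|\le\lambda_0$ with the following properties. The couplings
$\bK^*(\lambda)$ are critical, $\bK^*(0)=\bK^0$, $\beta_c(0)=\beta_0$, and the
$Z$'s equal $1$ at $\lambda=0$.

Let $\Lambda$ be an $(N,M)$-domain. Let $\cO_1,\dots,\cO_k$ consist of $n$ spins,
$m_1$ horizontal energies and $m_2$ vertical energies, with $k\ge2$ or $k=n=1$,
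and put $m=m_1+m_2$. In the free case, assume that the spins can be joined by a
path at distance at least $N$ from $\Lambda^c$. Then the cumulants satisfy
\begin{equation}\label{eq:main}
\av{\cO_1;\dots;\cO_k}_{\lambda,\beta_c(\lambda);\Lambda}
=Z_\sigma^nZ_1^{m_1}Z_2^{m_2}\av{\cO_1;\dots;\cO_k}_{\bK^*(\lambda);\Lambda}
+R_\Lambda ,
\end{equation}
\begin{equation}\label{eq:R}
|R_\Lambda|\le C^kk!\,M\,|\lambda|\;\frac{\sM(d)^n}{d^{\,m}}\;
\frac1{d^{\gamma/2}}\Big(\frac d\delta\Big)^{2\gamma}.
\end{equation}
Here $\sM(d)$ is the magnetization at the origin of the model $\bK^*$ with plus
spins on $\partial B_d$. The exponent is $\gamma=\theta$ if $n=0$ and
$\gamma=c_0\theta$ otherwise, where $c_0\in(0,1)$ depends only on $J_1/J_2$. On
straight cylinders and on tori, $d^{\gamma/2}$ can be replaced by $d^\gamma$.

The functions $\beta_c$ and $Q(\bK^*)$ do not depend on $\varsigma$. Hence, for
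each $\lambda$, $K_3^*\ge0$ for at least one choice of $\varsigma$. If $V$ is
invariant under reflection in a coordinate axis, then $K^*_3=0$. If $J_1=J_2$ and
$V$ has all the symmetries of the square, then $\bK^*=\bK^0$.
\end{theorem}

The critical triangular model with $K_3^*\ge0$ is isoradial in the embedding
$z\mapsto Q^{-1/2}z$. Its spin correlations with plus boundary conditions have a
conformally covariant scaling limit in every bounded simply connected domain
\cite[Theorem 1.3]{CIM}. In particular $\sM(d)\asymp d^{-1/8}$. For the isotropic
square lattice, all mixed spin and energy correlations have such a limit, with
plus or free boundary conditions, in every bounded finitely connected domain
whose boundary components are not points \cite[Theorem 1.3]{CHI}. Theorem
\ref{main}, with $d\asymp N\asymp a^{-1}$, transfers both results.

\begin{corollary}
Let $\Omega$ be a bounded finitely connected domain whose boundary components are
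not points. Let $\Lambda_a$ be $(c/a,M)$-domains, with $c,M$ fixed, such that
$a\Lambda_a\to\Omega$ in the Carath\'eodory sense used in \cite{CIM,CHI}. Take
$|\lambda|\le\lambda_0$, $\beta=\beta_c(\lambda)$ and distinct points
$z_i\in\Omega$.
\begin{enumerate}
\item Let $\Omega$ be simply connected, with plus boundary conditions. For every
$V$ there is $\mathcal C(\lambda)>0$ such that, with $\mathsf A=Q(\bK^*)^{-1/2}$,
\[
\lim_{a\to0}a^{-n/8}\av{\sigma_{\lfloor z_1/a\rfloor}\cdots
\sigma_{\lfloor z_n/a\rfloor}}_{\lambda,\beta_c;\Lambda_a}
=\mathcal C(\lambda)^n\av{\sigma_{\mathsf Az_1}\cdots\sigma_{\mathsf Az_n}}^+_{\mathsf A\Omega}.
\]
The right side is the conformally covariant Ising correlation function.
\item Let $J_1=J_2$ and let $V$ have the symmetries of the square. With plus or
free boundary conditions, every mixed correlation of spins and centered energies,
multiplied by $a^{-n/8-m}$, converges to $Z_\sigma^nZ_1^{m_1}Z_2^{m_2}$ times its
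conformally covariant nearest neighbor limit.
\end{enumerate}
\end{corollary}

\paragraph{Comparison with previous works.}
Energy correlations of \eqref{H} were constructed by fermionic Renormalization
Group (RG) methods in the plane \cite{GGM} and in the cylinder
\cite{AGG22,AGG23}. Boundary spins in the half-plane were treated in \cite{CGG},
and their Pfaffian structure for ferromagnetic pair interactions in \cite{ADTW}.
For $n=0$ and a straight cylinder, \eqref{eq:R} is the bound of
\cite[Theorem 1.1]{AGG22}, except that our $\lambda_0$ depends on the exponents.
The proof there uses the two reflection symmetries, and its reference model has
$K_3=0$. Without symmetry the third coupling is needed, as one sees by taking $V$
to be a diagonal coupling.

The closest result is the recent preprint \cite{OAIa}. It proves convergence of
mixed spin and energy correlations, without a rate, for $J_1=J_2$ and square
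symmetric $V$, in simply connected $C^2$ Jordan domains and in the plane. Theorem
\ref{main} removes the symmetry, the smoothness and the simple connectivity. It
also gives a rate and analyticity in $\lambda$.

We take two ideas from \cite{OAIa,OAIb}. One is to use conditional averages of
bounded functions of the spins as an exact RG step. The other is the comparison
estimate of Lemma \ref{buffer}. The decomposition into bulk and edge parts and
the choice of counterterms by a fixed point argument follow \cite{AGG22,AGG23}.
The flow equation of Section \ref{sec:step} is of the type introduced by Wegner
\cite{Weg}.

We do not reach $\theta=1$, and we do not claim that the exponents in
\eqref{eq:R} are optimal, in particular for spins. Mixed boundary conditions and
interfaces are not treated. For a general $V$, conformal covariance beyond item 1
of the corollary is only reduced to the same question for the triangular model.

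\medskip
The rest of the paper is organized as follows.

\paragraph{Section \ref{sec:nn}: the nearest neighbor model.}
We state how fast a bounded local function forgets a distant boundary condition,
in the bulk and next to a rough boundary. The proofs are in the appendices.

\paragraph{Section \ref{sec:step}: representation of the generating function.}
We define an exact change of scale for interactions and sources.

\paragraph{Section \ref{sec:flow}: the renormalized flow.}
There is one relevant coupling and there are two marginal ones. The exact
solution on a torus shows that the flow of the triangular model stays small. We
then choose the counterterms so that the flow of \eqref{H} approaches it.

\paragraph{Section \ref{sec:corr}: correlations.}
We follow the sources through all scales and prove Theorem \ref{main}.

\section{The nearest-neighbor model}\label{sec:nn}

From now on $\av\cdot$ is the critical nearest neighbor measure, with couplings
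$\bK^0$. The norm $\|f\|$ of a function is its supremum norm. Constants $c,C$
depend only on $J_1,J_2,V,\theta$ and may change from line to line.

\subsection{Conditional averages}

Let $\cA(X)$ be the algebra of functions of the variables $\epsilon_e$,
$e\subset X$. In the free case, only edges contained in $\Lambda$ are used. For a
box $B$ of radius at most $N/10$, let $P_B$ be the conditional expectation given
the spins on $\partial B$ and outside $B$. We make one exception. In the free
case, if $B$ meets a hole, we condition on the variables $\epsilon_e$ on
$\partial B$ and outside $B$.

In all cases $P_B$ maps $\cA(B)$ to itself, and this map depends only on
$\Lambda\cap B$. In the exceptional case the reason is the following. The
$\epsilon_e$ are independent, apart from the parity constraints on cycles. The
cycle space of the planar graph $\Lambda$ is spanned by the boundaries of all
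faces but one. Omit the only hole that meets $B$. Then every remaining constraint
lies inside $B$ or outside its interior.

Given disjoint vertex sets $A,A'$, let $Z(\sigma,\xi)$ be the partition function
with spins $\sigma$ on $A$ and $\xi$ on $A'$. Define the \emph{cross ratio}
\[
\sD(A,A')=\max\log\frac{Z(\sigma,\xi)Z(\sigma',\xi')}{Z(\sigma,\xi')Z(\sigma',\xi)} .
\]
A bound on $\sD$ is preserved by positive mixtures in $\sigma$ and in $\xi$. By the
Markov property, $\sD(A,A')$ is therefore at most the cross ratio of any two sets
that lie between $A$ and $A'$ and separate them.

\begin{lemma}[cf.\ \cite{OAIb}]\label{buffer}
Consider the critical couplings on any subgraph of $\Z^2$, with arbitrary external
fields and frozen spins. Then $\sD(A,A')$ is at most twice the value obtained with
constant configurations $\sigma,\sigma',\xi,\xi'$. If $A\subset B(x,r)$, if $A'$
avoids the interior of $B(x,R)$, and if $R\ge3r/2$, then
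$\sD(A,A')\le C(r/R)^{c_0}$.
\end{lemma}

\begin{proof}
The FKG lattice condition is preserved when spins are summed out. Hence
$\log\frac{Z(\sigma,\xi)Z(+,+)}{Z(\sigma,+)Z(+,\xi)}$ lies between $0$ and its value
$4J$ at $\sigma=\xi=-$. This gives the first claim.

Contract $A,A'$ to two vertices $o,o'$. Then $J$ is their effective coupling. The
inequality of Ding, Song and Sun \cite[Theorem 1.1]{DSS} states that in a finite
ferromagnet, for any field $g$ and any $h\ge0$,
\[
\av{\sigma_o}_{g+h}-\av{\sigma_o}_{g-h}\le\av{\sigma_o}_h-\av{\sigma_o}_{-h}.
\]
Take $h=\infty$ at $o'$ and $h=0$ elsewhere, and choose $g_o$ to cancel the
effective field at $o$. We get $\tanh J\le\av{\sigma_o\sigma_{o'}}_{g=0}$. By
monotonicity, this is at most the wired FK probability of crossing the annulus.
The box crossing property on rectangular lattices \cite{DLM} bounds that
probability by $\min\{1-c,C(r/R)^{c_0}\}$.
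\end{proof}

Changing the spins in one box at a time, we also get $\sD(A,A')\le C$ whenever $A$
is covered by boundedly many boxes whose doubles avoid $A'$. Moreover, in any
domain and for any $f$ supported in $B(x,r)$,
\begin{equation}\label{crude}
\osc P_{B(x,R)}f\le C(r/R)^{c_0}\|f\| .
\end{equation}

\subsection{Decay bounds: statement of the main results}

The first two propositions concern $\Z^2$. We write $\tau_y$ for translation by $y$.

\begin{proposition}\label{even}
There are linear functionals $\sa$, $\sfb$, $\sfc$ on even local functions, with
values in $\C$, $\C^2$, $\C^2$, with the following properties. They vanish on
constants, are unchanged by every $P_B$, and satisfy $\sa(\epsilon_e)\ne0$ and
\[
\sa(\tau_yf)=\sa(f),\qquad\sfb(\tau_yf)=\sfb(f)+\sa(f)y,\qquad\sfc(\tau_yf)=\sfc(f).
\]
For each $R$ there are functions $h^a,h^b,h^c$ of the spins on $\partial B_R$, with
$\|h^a\|\le C/R$ and $\|h^b\|,\|h^c\|\le C/R^2$. For $f\in\cA(B_r)$ and $r\le R$,
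\begin{gather}
|\sa(f)|\le Cr\|f\|,\qquad|\sfb(f)|+|\sfc(f)|\le Cr^2\|f\|,\nonumber\\
\big\|P_{B_R}f-\av f-\sa(f)h^a-\sfb(f)\cdot h^b-\sfc(f)\cdot h^c\big\|
\le C(r/R)^3\|f\| .\label{ope}
\end{gather}
\end{proposition}

\begin{proposition}\label{odd}
There is a linear functional $\sa_\sigma$ on odd local functions, unchanged by
every $P_{B_R}$, with $\sa_\sigma(\sigma_0)=1$. For odd $f$ supported in $B_r$ and
$r\le R$,
\[
|\sa_\sigma(f)|\le Cr^{1/8}\|f\|,\qquad
\|P_{B_R}f-\sa_\sigma(f)P_{B_R}\sigma_0\|\le C(r/R)^{1/8+c_0}\|f\| .
\]
\end{proposition}

We take $c_0<1$ small enough for both Lemma \ref{buffer} and Proposition
\ref{odd}. Recall that $\|P_{B_R}\sigma_0\|\asymp R^{-1/8}$ \cite{CIM}.

\begin{proposition}\label{edge}
Let $\Lambda$ be an $(N,M)$-domain and $R\le N/10$. For
$z\in\Lambda^c\cap B_{R/50}$, let $\Delta(z)$ be the least constant such that
$\osc P_{B_R}f\le\Delta(z)\|f\|$ for all $f\in\cA(B(z,r))$. For every
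$r/2$-separated set $\mathcal Z$ of such points,
\[
\Delta(z)\le Cr/R+o(1),\qquad\sum_{z\in\mathcal Z}\Delta(z)\le C(r/R)^{1/2}+o(1).
\]
In a straight cylinder the sum is at most $Cr/R+o(1)$. Here $o(1)\to0$ as
$r\to\infty$ with $R/r$ bounded, uniformly in $\Lambda$.
\end{proposition}

The three propositions are proved in Appendices \ref{appA}, \ref{appB} and
\ref{appC}.

\subsection{The triangular model on a torus}

Fix a sublattice $\Gamma\subset\Z^2$ and let $\mathbb T_N=\Z^2/N\Gamma$, with $N$
even. Let $Z_h$, $h\in\Z_2^2$, be the partition functions with periodic or
antiperiodic spins in the two directions. They are sums over the variables
$\epsilon_e$ with prescribed holonomy. Put $\mu=1-\det Q$. Then $\mu$ and
$\hat Q=Q/\sqrt{\det Q}$ are local coordinates for $\bK$ near $\bK^0$.

\begin{proposition}\label{torus}
For a suitable $\Gamma$ there are four linear combinations $\mathcal Z_\alpha$ of
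the $Z_h$, with coefficients $\pm1$, such that
$\rho_N=(\mathcal Z_1,\mathcal Z_2,\mathcal Z_4)/\mathcal Z_3$ has the following
properties.
\begin{enumerate}
\item As a function of $(N\mu,\hat Q)$, it is holomorphic and uniformly bounded on
a fixed complex neighborhood of $(0,Q(\bK^0))$. At $\bK^0$,
$\max_hZ_h\le C|\mathcal Z_3|$.
\item For large $N$ and all $\mathbf k\in\C^3$,
$|D\rho_N(\bK^0)\mathbf k|\ge c(N|D\mu\,\mathbf k|+|\mathbf k|)$.
\item For real critical $\bK$ near $\bK^0$, the moduli of the components of
$\rho_N$ converge. Their limit is an injective function of $Q$ that does not
depend on $\varsigma$.
\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{appD}. We now use $\rho_N$ to measure $\sa$ and
$\sfc$. Let $\rho'(f)$ be the first order change of $\rho_N$ at $\bK^0$ when $f$ is
added to the exponent of the Gibbs weight. By item 1,
$\rho'(f)=\sum_hq_h\av f_h$, with bounded coefficients that sum to zero. Each
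$\av\cdot_h$ is invariant under translations and under $P_{B_R}$, where
$R=\lfloor N/10\rfloor$. Applying \eqref{ope} to $\tau_{\hat e_l}\epsilon_e-\epsilon_e$
gives $\rho'(h^b)=O(N^{-3})$. Hence there is a linear map $\mathsf H_N$ such that,
for $f\in\cA(B_r)$ and $r\le N/3$,
\begin{equation}\label{response}
|\mathbb T_N|\,\rho'(f)=\mathsf H_N(\sa(f),\sfc(f))+O(r^3N^{-1}\|f\|),
\qquad|\mathsf H_N(\sa,\sfc)|\le C(N|\sa|+|\sfc|).
\end{equation}
Take $f=f_{\mathbf k}=\sum_ik_i\sigma_0\sigma_{v_i}$, for which the left side is
$D\rho_N(\bK^0)\mathbf k$, and let $N\to\infty$. Item 2 shows that
\begin{equation}\label{span}
\mathbf k\mapsto(\sa(f_{\mathbf k}),\sfc(f_{\mathbf k}))\ \text{ is invertible}.
\end{equation}
It also shows that $\sa(f_{\mathbf k})=0$ implies $D\mu\,\mathbf k=0$. These two
linear forms are thus proportional, and for large $N$
\begin{equation}\label{lower}
|\mathsf H_N(\sa,\sfc)|\ge c(N|\sa|+|\sfc|).
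\end{equation}

\section{Polymer representation of the generating function}\label{sec:step}

The scales are $\ell_j=L^j\ell_0$. We choose in turn a large $L$, a large even
$\ell_0$, two large constants $A_0$ and $A$, a small $\eta$, and finally
$\lambda_0$. Constants $C$ do not depend on these choices. Constants $C_*$ may
depend on $L$ and $\ell_0$.

\subsection{Interactions and sources}

A \emph{polymer} is a finite connected set $X\subset\mathbb S$. Its size $|X|_\ell$
is the least number of boxes of radius $\ell$ that cover it. An \emph{interaction}
is a family $\Phi_X\in\cA(X)$, with norm
\[
\|\Phi\|_\ell=\sup_y\sum_{X\cap B(y,\ell)\ne\emptyset}e^{|X|_\ell}\|\Phi_X\| .
\]
Let $t_1,\dots,t_k$ be commuting variables with $t_i^2=0$, and let
$t_I=\prod_{i\in I}t_i$. A \emph{source} is a family
$O_X=\sum_{I\ne\emptyset}t_IO_{I,X}$. Here $O_{I,X}=0$ unless $X$ contains all
$p_i$, $i\in I$. The function $O_{I,X}$ may depend on the $\epsilon_e$,
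$e\subset X$, and on the spins among the $\cO_i$, $i\in I$. Given weights
$\kappa_i>0$, with $\kappa_I=\prod_{i\in I}\kappa_i$, we set
\[
\|O\|_\ell=\sum_I\kappa_I\sum_Xe^{|X|_\ell}\|O_{I,X}\|,\qquad
\Xi(\Phi,O)=\Big\langle\exp\sum_X(\Phi_X+O_X)\Big\rangle .
\]

The initial interaction $\Phi_0$ is the difference between the exponent of the
Gibbs weight under study and that of $\av\cdot$. Each term is attached to the box
$B(y,r_0)$ around its first point. Our rule for the free case ensures that it
belongs to $\cA(B(y,r_0))$. The initial source consists of the $t_i\cO_i$,
attached to $B(p_i,1)$. The cumulant in \eqref{eq:main} is then the coefficient of
$t_1\cdots t_k$ in $\log\Xi$.

To \emph{normalize} a term is to subtract its value at the all plus
configuration. This changes $\log\Xi$ by that constant, and the norm of the
result is at most its oscillation. Interactions are always kept normalized. For
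sources we shall say when we normalize.

\subsection{One change of scale}

Let $\ell'=L\ell\le N/10$. Call $X$ \emph{small} if $|X|_\ell\le\sqrt L$, and
\emph{large} otherwise. The \emph{anchor} of a term $\Phi_X$ is the
lexicographically first point of $X$. For small $X$ this also makes sense on a
cylinder or a torus. The anchor of $O_{I,X}$ is $p_{\min I}$. Let $e_x$ be the
horizontal edge at $x$, and put
\[
\mathcal E_x=\frac{P_{B(x,\ell)}\epsilon_{e_x}-\av{\epsilon_{e_0}}_{\Z^2}}
{\ell\,\sa(\epsilon_{e_0})}\quad\text{if }B(x,\ell)\subset\Lambda,
\qquad\mathcal E_x=0\quad\text{otherwise}.
\]
By Proposition \ref{even}, $\|\mathcal E_x\|\le C\ell^{-2}$. In the plane,
$\mathcal E_0-\mathcal E_{\ell\hat e_l}$ has $\sa=0$, $\sfc=0$ and $\sfb=-\hat e_l$.
Given a vector $b\in\C^2$, to be fixed below, define
\[
F_x=(\text{sum of the small terms with anchor }x)
+\sum_{l=1}^2b_l(\mathcal E_x-\mathcal E_{x+\ell\hat e_l}),
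\qquad g_x=F_x-P_{B(x,\ell')}F_x .
\]
The added terms sum to zero over $x$.

Let $\Psi$ consist of the large terms of $\Phi+O$, unchanged, and of the $F_x$,
attached to $B(x,\ell')$. We attach $g_x$ to the same box. Let $\|\cdot\|'$ be the
sum of the interaction and source norms at scale $\ell'$, with weight
$e^{2|X|_{\ell'}}$. A connected set satisfies $|X|_{\ell'}\le1+C|X|_\ell/L$.
Therefore
\begin{equation}\label{large}
\text{large terms with }|X|_\ell\ge\nu\text{ contribute to }\|\Psi\|'
\text{ at most }CL^2e^{-\nu/2}\text{ times their norm}.
\end{equation}
In particular $\|\Psi\|'+\|g\|'\le C_*(\|\Phi\|_\ell+\|O\|_\ell+|b|)$.

We now solve, for $0\le u\le1$ and with initial value $\Psi$,
\begin{equation}\label{ode}
\frac{d}{du}\Psi(u)=-\sum_xg_x\exp\Big(-\sum_{Y\cap B(x,\ell')\ne\emptyset}\Psi_Y(u)\Big).
\end{equation}
The exponential is expanded, and each product $g_x\Psi_{Y_1}\cdots\Psi_{Y_q}$ is
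attached to the polymer $B(x,\ell')\cup Y_1\cup\dots\cup Y_q$.

\begin{lemma}\label{flow}
If $\|\Psi\|'+\|g\|'\le c$, the solution exists up to $u=1$ and preserves $\Xi$.
The family $\Psi(1)$ is holomorphic in $(\Psi,g)$, with linear part $\Psi-g$, and
$\|\Psi(1)\|_{\ell'}\le C(\|\Psi\|'+\|g\|')$. The same bound holds for the source
parts alone. The term $\Psi_X(1)$ depends only on the data attached to subsets of
$X$.
\end{lemma}

\begin{proof}
The equations for the subsets of a finite set form a closed finite dimensional
system. This gives locality and holomorphy, so only an a priori bound is needed.
Write $|X|=|X|_{\ell'}$ and
\[
n_y(u)=\sum_{X\cap B(y,\ell')\ne\emptyset}e^{(2-u)|X|}\|\Psi_X(u)\|
\]
for the interaction part. Suppose that all $n_y$, and the analogous source norm,
are at most $1$. If a product in \eqref{ode} meets $B(y,\ell')$, then either
$B(x,\ell')$ or some $Y_i$ meets it. The $g_x$ whose box meets a given $Y$ have
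total norm at most $C|Y|\,\|g\|'$. Since the size is subadditive,
\[
\dot n_y\le C\|g\|'+(C\|g\|'-1)\sum_{Y\cap B(y,\ell')\ne\emptyset}
|Y|e^{(2-u)|Y|}\|\Psi_Y\|\le C\|g\|' .
\]
The term $-1$ comes from differentiating the weight. For the source norm we single
out a factor that carries a variable $t_i$, instead of one that meets
$B(y,\ell')$. The same computation bounds its derivative by $C$ times the source
part of $\|g\|'$.

Finally,
\[
\frac{d\Xi}{du}=-\sum_x\Big\langle g_x\exp\sum_{Y\cap B(x,\ell')=\emptyset}\Psi_Y\Big\rangle=0,
\]
because $P_{B(x,\ell')}g_x=0$. In the exceptional free case the box avoids the path
that joins the marked spins. Their relative signs are then functions of the
$\epsilon_e$ outside the box, and the global sign is independent of all the
$\epsilon_e$. So the identity holds in that case too.
\end{proof}

After normalization, $\Psi(1)$ is the pair $(\Phi',O')$ at scale $\ell'$. We write
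this map as $\sT+\sN$, where $\sT$ is its linear part. Thus $\sT$ keeps the large
terms and replaces $F_x$ by $P_{B(x,\ell')}F_x$. By Cauchy's estimates, $\sN$ has
Lipschitz constant at most $C_*\eta$ on a ball of radius $\eta$. Its source part
vanishes at $O=0$, so it is Lipschitz in $(\Phi,b)$ with constant $C_*\|O\|$.

\section{The renormalized flow and the counterterms}\label{sec:flow}

\subsection{Bulk and edge parts}

Let $U$ be a translation invariant interaction on $\Z^2$, at scale $\ell$. We take
$b$ to be $\sfb$ of the sum of the small terms with anchor $0$. Then
$\sfb(F_0)=0$. The \emph{running coupling constants} are
\[
s(U)=\sum_{X\text{ with anchor }0}\big(\ell\,\sa(U_X),\sfc(U_X)\big)\in\C^3 .
\]
The terms with anchor $0$ satisfy
$\sum e^{|X|_\ell}\|U_X\|\le\ell^{-2}\|U\|$, and each lies in a box of radius
$3\ell|X|_\ell$. So Proposition \ref{even} and \eqref{large} give
$|b|+|s(U)|\le C\|U\|$ and
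\begin{equation}\label{linear}
s(\sT U)=\operatorname{diag}(L,1,1)\,s(U),\qquad
\|\sT U\|\le CL^{-1}\|U\|+CL|s(U)| .
\end{equation}
The factor $L^{-1}$ is the product of $L^{-3}$, from \eqref{ope}, and $L^2$, from
the volume of a box.

Each model thus has a flow $U_j$ in the plane. In a domain we use at each step the
vector $b$ of this flow, and obtain interactions $\Phi_j$. Call $X$
\emph{regular} if $X\subset\Lambda$ and $\operatorname{diam}X<N/3$. By locality,
$\Phi_{j,X}=U_{j,X}$ for regular $X$. The other terms form the \emph{edge part}
$E_j$. A star will always refer to a triangular model.

\begin{lemma}\label{edgeflow}
As long as $\|\Phi_0\|$ and the $\|U_i\|$, $i\le j$, are at most $\eta$, we have
\[
\|\Phi_j\|\le C_*\big(\|\Phi_0\|+\max_{i\le j}\|U_i\|\big).
\]
Suppose that two such flows satisfy $\|\Phi_0-\Phi_0^*\|\le C_*|\lambda|$ and
$\|U_i-U_i^*\|\le C_*|\lambda|\ell_i^{-\theta}$. Then
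$\|\Phi_j-\Phi_j^*\|\le C_*|\lambda|\ell_j^{-\theta/2}$. On straight cylinders and
tori the exponent is $\theta$.
\end{lemma}

\begin{proof}
We claim that $\|\sT E\|\le CL^{-1/2}\|E\|$ for an edge interaction $E$, with
$L^{-1}$ on straight cylinders and tori. Large terms are covered by \eqref{large}.
A small edge term meets a hole.

Put $R=\ell'/2$. The anchors whose new box meets a given $B(y,\ell')$ lie in
boundedly many boxes $B(y',R/100)$. For an anchor $x$ in such a box,
$B(y',R)\subset B(x,\ell')$. It is therefore enough to bound the oscillation after
applying $P_{B(y',R)}$. The terms of size $\nu$ lie in boxes $B(z,r)$, where
$r=6\nu\ell$ and $z$ runs over an $r/2$-separated subset of $\Lambda^c$. The terms in
one such box have total supremum norm at most $C\nu^2e^{-\nu}\|E\|$. Proposition
\ref{edge} gives
\[
\|\sT E\|\le C\sum_{\nu\le\sqrt L}\nu^2e^{-\nu}\big((\nu/L)^{1/2}+o(1)\big)\|E\|
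+CL^2e^{-\sqrt L/2}\|E\| .
\]
This proves the claim for $\ell_0$ large. The straight case is identical.

Consequently $\|E_{j+1}\|\le(CL^{-1/2}+C_*\eta)\|E_j\|+C_*\|U_j\|$. The differences
$E_j-E_j^*$ and $U_j-U_j^*$ obey the same inequality. Iterating proves the lemma.
\end{proof}

\subsection{The flow of the triangular model}

The two marginal couplings do not decay, and their nonlinear corrections could
accumulate. The exact solution rules this out.

\begin{lemma}\label{bounded}
For complex critical $\bK^*$ close enough to $\bK^0$, the flow $U_j^*$ exists for
all $j$, and $\|U_j^*\|\le C_*|\bK^*-\bK^0|$.
\end{lemma}

\begin{proof}
Suppose that $u_j=\max_{i\le j}\|U^*_i\|\le\eta$. Run the flow up to scale $\ell_j$
on $\mathbb T_N$, with $N=A_0\ell_j$. The terms and the subtracted constants are the
same for the four holonomies. So $\rho_N(\bK^*)$ can be computed from
$\Phi_j^*$, whose terms have total norm at most $C_*A_0^2u_j$.

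The edge terms have size at least $A_0/9$, and so they contribute at most
$C_*A_0^2e^{-cA_0}u_j$. Apply \eqref{response} to the regular terms, and let
$s(U_j^*)=(\ell_j\sa,\sfc)$. We obtain
\[
|\rho_N(\bK^*)-\rho_N(\bK^0)-\mathsf H_N(\sa,\sfc)|
\le C_*A_0^{-1}u_j+C_*A_0^4u_j^2 .
\]
Since $\mu(\bK^*)=0$, item 1 of Proposition \ref{torus} gives
$|\rho_N(\bK^*)-\rho_N(\bK^0)|\le C|\bK^*-\bK^0|$. By \eqref{lower},
\[
|s(U^*_j)|\le C|\bK^*-\bK^0|+C_*A_0^{-1}u_j+C_*A_0^4u_j^2 .
\]
Insert this in \eqref{linear}. For $A_0$ large and then $\eta$ small, we get
$\|U^*_{j+1}\|\le\frac12u_j+C_*|\bK^*-\bK^0|$. The lemma follows by induction.
\end{proof}

\subsection{Choice of the counterterms}

We shall use the following fixed point lemma twice.

\begin{lemma}\label{fixed}
Let $\sT:\mathcal X_j\to\mathcal X_{j+1}$, $s:\mathcal X_j\to\C^p$ and
$\iota:\C^p\to\mathcal X_0$ be uniformly bounded linear maps between Banach
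spaces. Assume that $s\iota$ is the identity, that $s\sT=\mathsf Ls$ with
$\mathsf L$ diagonal and $\mathsf L\ge1$, and that
$\|\sT x\|\le\frac q2\|x\|+C_*|sx|$ for some $q<1$. Let $\|y\|\le\kappa$. Let $G_j$ be
maps with $\|G_j(0)\|\le\kappa q^j$ and with a sufficiently small Lipschitz
constant on a ball of radius $C_*\kappa$. Then there is $z\in\C^p$ such that the
solution of
\[
x_0=y+\iota z,\qquad x_{j+1}=\sT x_j+G_j(x_j)
\]
satisfies $\|x_j\|\le C_*\kappa q^j$. It is holomorphic in any parameters on which
the data depend holomorphically.
\end{lemma}

\begin{proof}
Given a trial sequence $x$, put $z=-sy-\sum_i\mathsf L^{-i-1}sG_i(x_i)$. Define
$x'_0=y+\iota z$ and $x'_{j+1}=\sT x'_j+G_j(x_j)$. Then
$sx'_j=-\sum_{i\ge j}\mathsf L^{j-i-1}sG_i(x_i)$, and hence
\[
\sup_jq^{-j}\|x'_j\|\le C_*\Big(\|y\|+\sup_iq^{-i}\|G_i(x_i)\|\Big).
\]
The same bound holds for differences. So $x\mapsto x'$ is a contraction of a ball
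in this weighted norm.
\end{proof}

\begin{proposition}\label{counter}
Let $\theta'=(1+\theta)/2$. There are analytic functions $\beta_c(\lambda)$ and
$\bK^*(\lambda)$, with $\bK^*$ critical, such that the flows of \eqref{H} at
$\beta_c$ and of the model $\bK^*$ satisfy
\[
\|U_j^*\|\le C_*|\lambda|,\qquad\|U_j-U_j^*\|\le C_*|\lambda|\ell_j^{-\theta'} .
\]
They have the properties listed in the last paragraph of Theorem \ref{main}.
\end{proposition}

\begin{proof}
Fix a critical $\bK^*$ near $\bK^0$ and a small $\lambda'$. Consider the model with
couplings $\bK$ and additional interaction $\lambda'V$. Its initial interaction is
affine in $(\bK,\lambda')$. We apply Lemma \ref{fixed} to $x_j=U_j-U_j^*$, with
$q=L^{-\theta'}$ and $G_j(x)=\sN(U_j^*+x)-\sN(U_j^*)$. Here $y$ is the interaction
$\lambda'V$. The map $\iota$ takes values in the triangular interactions, and
exists by \eqref{span}. The remaining hypotheses follow from \eqref{linear} and
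Lemma \ref{bounded}.

We obtain a holomorphic function $\bK(\bK^*,\lambda')$ with $\bK(\bK^*,0)=\bK^*$. The
ray $\beta(J_1,J_2,0)$ is transversal to the critical surface. So the implicit
function theorem solves
\[
\bK(\bK^*,\beta\lambda)=\beta(J_1,J_2,0)
\]
for $(\beta,\bK^*)$, analytically in $\lambda$. The solution is real for real
$\lambda$.

Next we show that at most one $\beta$ near $\beta_0$ gives a flow that stays in the
ball of radius $\eta$. Let $x_j$ be the difference of two such flows, and let
$D=\sup_j2^{-j}\|x_j\|$. The first component of $s(x_j)$ is bounded in $j$. Solving
its recursion backwards shows that it is at most $C_*\eta2^jD$. The other two
components are at most $C\|x_0\|+C_*\eta2^jD$. By \eqref{linear},
$D\le C_*\|x_0\|$. Thus the first component of $s(x_0)$ is at most
$C_*\eta\|x_0\|$. Since $\partial_\beta\mu\ne0$, and $\sa(f_{\mathbf k})$ is
proportional to $D\mu\,\mathbf k$, this forces $x_0=0$. Hence $\beta_c$ does not
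depend on $\varsigma$.

By Lemma \ref{edgeflow}, on any sequence of dilates of a torus the ratios
$Z_h/Z_{h'}$ of \eqref{H} and of $\bK^*$ differ by $o(1)$. So item 3 of Proposition
\ref{torus} determines $Q(\bK^*)$ from the model \eqref{H} alone. It follows that
$Q$ does not depend on $\varsigma$. Using also the images of $\mathbb T_N$ under a
lattice symmetry of \eqref{H}, we see that $Q$ is invariant under that symmetry.
The remaining claims follow from $Q_{12}=\varsigma\sinh2K_3^*$ and $\det Q=1$.
\end{proof}

\subsection{Renormalization of the observables}

Consider one observable at the origin of $\Z^2$, with $\kappa_1=1$. Its flow $O_j$
is linear in the source. We normalize energy sources, but not spin sources, which
remain odd. For an energy, let $\Delta=1$, $\gamma=\theta$ and
$s(O)=\sum_X\sa(O_X)$. For a spin, let $\Delta=1/8$, $\gamma=c_0\theta$ and
$s(O)=\sum_X\sa_\sigma(O_X)$. Put $w_j=\ell_j^{-\Delta}|s(O^*_j)|$.

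\begin{proposition}\label{vertex}
We have $\|O_j^*\|\le C_*w_j$ and $w_{j+1}\le w_j\le2Lw_{j+1}$. There is an analytic
$Z(\lambda)$, with $Z(0)=1$, such that
\[
\|Z^{-1}O_j-O_j^*\|\le C_*|\lambda|\ell_j^{-\gamma}w_j .
\]
If $\lambda$ is real and $d\asymp\ell_j$, then $w_j$ is at most a constant times
$1/d$ for an energy, and at most a constant times $\sM(d)$ for a spin.
\end{proposition}

\begin{proof}
Use the norm $|O|=\ell^\Delta\|O\|_\ell$. Propositions \ref{even} and \ref{odd} give
\[
|s(O)|\le C|O|,\qquad s\sT=s,\qquad|\sT O|\le CL^{-1}|O|+C|s(O)|,
\]
with $L^{-c_0}$ in place of $L^{-1}$ for a spin. The map $\sN$ acts on $O$ with norm
at most $C_*\eta$, and $s(O_0)\ne0$. By induction, $|O_j^*|\le C_*|s(O_j^*)|$ and
$s(O_{j+1}^*)/s(O_j^*)=1+O(C_*\eta)$. This is the first claim.

Apply Lemma \ref{fixed} to $x_j=Z^{-1}O_j-O_j^*$, with free parameter $Z^{-1}-1$. By
Proposition \ref{counter},
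$|G_j(0)|\le C_*|\lambda|\ell_j^{-\theta'}(1+C_*\eta)^j$. We may thus take
$q=L^{-\gamma'}$ for some $\gamma'>\gamma$. The factors $(1+C_*\eta)^j$ are absorbed
in $\gamma'-\gamma$, and the second claim follows.

For the last claim we run the starred flow in a finite domain. The nonregular
source terms lie on large polymers. By \eqref{large} and induction, their norm is
at most $C_*w_j$. Their total supremum norm is therefore at most
$C_*e^{-cN/\ell_j}w_j$.

For a spin, take plus spins on $\partial B_d$, let $N=d$, and stop at the last $j$
with $A_0\ell_j\le d$. Proposition \ref{odd} gives
\[
\sM(d)=\frac{\av{\sum_XO^*_{j,X}\,e^{\sum_X\Phi^*_{j,X}}}}{\av{e^{\sum_X\Phi^*_{j,X}}}}
=s(O_j^*)\av{\sigma_0}\big(1+O(C_*A_0^{-c_0})+O(C_*A_0^3\eta)\big).
\]
Since $\av{\sigma_0}\asymp d^{-1/8}$, the claim follows. Bounded $d$ causes no
difficulty.

For an energy, take $\mathbb T_N$ with $N=A_0\ell_j$. Differentiate $\rho_N$ at
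$\bK^*$ with respect to the coupling of the marked edge. By translation
invariance and item 1 of Proposition \ref{torus}, the derivative is $O(1/N)$. By
\eqref{response} and \eqref{lower}, its modulus is at least
$(c-C_*A_0^{-1}-C_*A_0^3\eta)|s(O_j^*)|/N$. Hence $|s(O_j^*)|\le C$.
\end{proof}

This defines $Z_\sigma$, $Z_1$ and $Z_2$.

\section{Correlation functions: proof of Theorem \ref{main}}\label{sec:corr}

Let $\lambda$ be real. In the interacting model we divide each $\cO_i$ by its
constant $Z$. We run both flows in $\Lambda$ as long as $\ell\le N/10$. Put
$\vartheta=\gamma/2$, or $\vartheta=\gamma$ on straight cylinders and tori. Lemma
\ref{edgeflow} and Proposition \ref{counter} give
\begin{equation}\label{diff}
\|\Phi_j\|+\|\Phi_j^*\|\le C_*|\lambda|,\qquad
\|\Phi_j-\Phi_j^*\|\le C_*|\lambda|\ell_j^{-\vartheta}.
\end{equation}
We write $\lesssim$ for inequalities whose constants may depend on all our
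choices, but not on $k$, $\lambda$ or $\Lambda$. We take $A>10L$.

\paragraph{Scales below $d$.}
While $A\ell_j\le d$, we normalize only the energy terms with $|I|=1$. We use the
weights $\kappa_i=\eta/(kw_{i,j})$, where $w_{i,j}$ is the number $w_j$ for $\cO_i$.
The regular terms with $|I|=1$ are those of the plane flows, and Proposition
\ref{vertex} controls them.

Every other source term has size $|X|_{\ell_j}\ge c|I|d/\ell_j$. Passing to the next
weights multiplies it by at most $(2L)^{|I|}$. We change the weights before
applying Lemma \ref{flow}. By \eqref{large}, these terms then enter with a factor at
most $CL^2(2L)^{|I|}e^{-c|I|A}$. For $A$ large, this is as small as we wish,
uniformly in $I$. By induction on $j$, using \eqref{diff} and Cauchy's estimates
for the differences,
\begin{equation}\label{phase1}
\|O_j\|+\|O_j^*\|\le C_*\eta,\qquad\|O_j-O_j^*\|\lesssim|\lambda|\ell_j^{-\vartheta}.
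\end{equation}
These bounds hold up to the first index $j_1$ with $A\ell_{j_1}>d$. There
$\ell_{j_1}\asymp d$.

\paragraph{Scales above $d$.}
From $j_1$ on we freeze the weights and normalize all source terms. The one
exception is the top component $O_{\rm top}$, with $I=\{1,\dots,k\}$, which we
normalize only once $A\ell_j>\delta$. Constants removed from the other components
do not affect the cumulant.

By \eqref{crude} and \eqref{large}, $\|\sT O\|\le CL^{-c_0}\|O\|$. This includes an
unnormalized $O_{\rm top}$, whose polymers are large. If $n=0$ the factor improves to
$CL^{-1}$. Indeed, let $f\in\cA(B(p,r))$, and let $t$ be the distance from $p$ to
$\Lambda^c$, truncated at $\ell'$. If $t>2r$, averaging in $B(p,t/2)$ gains a factor
$Cr/t$, by Proposition \ref{even}. Averaging further in $B(p,\ell')$ gains a factor
$C\max\{r,t\}/\ell'+o(1)$, by the first bound of Proposition \ref{edge}.

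In both cases the linear factor, plus the Lipschitz constant $C_*\eta$ of $\sN$, is
at most $\frac12L^{-\gamma}$. Therefore, for $j\ge j_1$,
\begin{equation}\label{phase2}
\|O_j\|+\|O_j^*\|\lesssim(d/\ell_j)^\gamma,\qquad
\|O_j-O_j^*\|\lesssim|\lambda|d^{-\vartheta}(d/\ell_j)^\gamma .
\end{equation}

The new top component is the sum of a term linear in $O_{\rm top}$ and of terms at
least quadratic in the other components. While $A\ell_j\le\delta$, the polymers of
$O_{\rm top}$ have size at least $cA$. By \eqref{large},
\[
\|O_{{\rm top},j+1}\|\le L^{-3}\|O_{{\rm top},j}\|+C_*\|O_j\|^2 ,
\]
and so $\|O_{{\rm top},j}\|\lesssim(d/\ell_j)^{2\gamma}$ in this range. Afterwards the
same recursion holds with $\frac12L^{-\gamma}$ in place of $L^{-3}$, which gives
\[
\|O_{{\rm top},j}\|\lesssim(d/\delta)^{2\gamma}(\delta/\ell_j)^\gamma .
\]
The constant removed from $O_{\rm top}$ at step $j$, multiplied by
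$\kappa_1\cdots\kappa_k$, obeys the same bound. Applying these recursions to the
differences, with \eqref{diff} and \eqref{phase2}, gives the same bounds with an
extra factor $|\lambda|d^{-\vartheta}$. The sums of the removed constants in the two
models therefore differ by
\begin{equation}\label{consts}
\lesssim(\kappa_1\cdots\kappa_k)^{-1}|\lambda|d^{-\vartheta}(d/\delta)^{2\gamma}.
\end{equation}

\paragraph{The last scale.}
At the last scale $\ell\asymp N\ge\delta$. Every nonzero term meets $\Lambda$, so
$\sum_X\|\Phi_X-\Phi_X^*\|\lesssim M|\lambda|N^{-\vartheta}$. The two interactions are
real. They define two probability measures whose total variation distance obeys
the same bound.

What remains of the cumulant is the top coefficient of
$\log\av{e^{\sum_XO_X}}_\Phi$, where $\av\cdot_\Phi$ is the measure defined by $\Phi$.
It is the expectation of $O_{\rm top}$ plus a convergent series of terms at least
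quadratic in $O$. By \eqref{phase2} and the bounds on $O_{\rm top}$, its values in
the two models differ by at most $M$ times the right side of \eqref{consts}, up to
a constant.

Finally, Proposition \ref{vertex} gives
$(\kappa_1\cdots\kappa_k)^{-1}\le\bar C^{\,k}k^k\,\sM(d)^nd^{-m}$ for a constant
$\bar C$. Since $k^k\le e^kk!$, this proves \eqref{eq:R}. \qed

\appendix

\section{Proof of Proposition \ref{even}}\label{appA}

We may assume that $r$ is large.

\paragraph{Grassmann variables.}
The edges with $\epsilon_e=-1$ form an even subgraph of the dual lattice, of weight
$\prod t_e$, where $t_e=e^{-2K_e}$. We use the following facts from
\cite[Section 2]{AGG22}, applied to the dual lattice. Give each half of each dual
edge a Grassmann variable, and let $E_e$ be the product of the two variables of
$e$. There is a translation invariant antisymmetric matrix $D$ of finite range
such that the expansion of $\int e^{-\psi D\psi/2}$ in the $t_e$ reproduces the sum
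over even subgraphs term by term. The weight $t_e$ enters only through a term
$t_eE_e$. This holds on finite cylinders, and expectations in the plane are
limits. In the plane, the propagator $G=D^{-1}$ satisfies
\begin{equation}\label{G}
|\nabla^jG(x,y)|\le C|x-y|^{-1-j},\qquad j\le2 .
\end{equation}
Every even local function $f$ is represented by a polynomial $\hat f$ in the $E_e$.

The same section computes the Fourier symbol of $D$ after elimination of the
horizontal variables. It shows that the constant solutions of $Dp=0$ are
parametrized by the vertical variables $\phi=(\phi_+,\phi_-)$. The horizontal
variables are then $(\phi_+\mp\phi_-)/(1+t_1)$. The affine solutions are
$\phi^0+x_1\phi^1+x_2\phi^2$ with $\phi^2=\mathsf J\phi^1$, where $\mathsf J$ is a nonzero
multiple of a rotation by $\pi/2$. Choose a basis $p_1,\dots,p_4$ of the affine
solutions, with $p_1,p_2$ constant and
\begin{equation}\label{shift}
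p_3(\cdot+y)=p_3+y_1p_1+y_2p_2 .
\end{equation}

Call $f=\prod_ew_e^{\mathbf 1(\epsilon_e=-1)}$, with $w_e>0$, \emph{Gaussian}. Then
$\hat f=e^{-\psi W\psi/2}$ and $\av f^2=\det(1+WG)$. The propagator with $f$ inserted is
\[
G_f=G-GA_fG,\qquad A_f=(1+WG)^{-1}W .
\]
The following bound is uniform in the weights $w_e$.

\begin{lemma}\label{apriori}
Let $f$ be Gaussian and not involve the edges of $B_{6r}\setminus B_r$. Let $u,v$ be
vectors supported within a bounded distance of $B_{3r}\setminus B_{2r}$ and of
$B_{5r}\setminus B_{4r}$, respectively. Then
$|u^TG_fv|\le Cr\|u\|_2\|v\|_2$.
\end{lemma}

\begin{proof}
Split $u$ and $v$ into $O(r)$ pieces. Each piece consists of variables of one type,
on the dual edges that cross a straight segment of $\lfloor r/100\rfloor$ edges. By
the Cauchy--Schwarz inequality, it is enough to prove the bound
$C\|u\|_2\|v\|_2$ for two pieces, with segments $I,I'$.

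Choose a simple cycle $\mathcal C$ of the spin lattice that contains $I$ and $I'$.
It should have length $O(r)$, stay at distance $cr$ from the edges of $f$, and
coincide with a line in the $r/10$-neighborhood of each segment. The two
remaining arcs should be at distance at least $cr$ from each other.

Work on a large cylinder. Expand the Grassmann integral in the terms $t_eE_e$ with
$e\in\mathcal C$, and assign $\sqrt{t_e}$ to each side. We get
$\sum_S\mathsf L(S)\mathsf R(S)$, where $S$ is the set of crossing edges and
$\mathsf L,\mathsf R$ are the outer and inner integrals. Every complete even subgraph
has the same sign. Hence, for fixed $S$, all terms of $\mathsf R(S)$ have the same
sign, and so do those of $\mathsf L(S)$. Thus $|\mathsf L|$ and $|\mathsf R|$ are the
outer and inner spin partition functions, with spins $\tau$ on $\mathcal C$. They
are even functions of $\tau$. Put $F=\log|\mathsf L/\mathsf R|$.

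We claim that $F$ changes by $O(1)$ if $S$ is changed only in $I\cup I'$. First
change the spins inside $I$. By Lemma \ref{buffer}, the change of $\log|\mathsf L|$
equals, up to $O(1)$, the change in a half box of size $r/20$ along $I$, with plus
spins on its other three sides. The same holds for $\log|\mathsf R|$, with the
mirror image half box. These two changes cancel. The same applies to $I'$.

It remains to flip all spins on one of the two remaining arcs. Let $F_{\pm\pm}$ be
the values of $F$ for the four choices of signs on the arcs, with the spins inside
$I\cup I'$ fixed. Evenness and the previous step give $F_{++}=F_{--}+O(1)$ and
$F_{+-}=F_{-+}+O(1)$. Lemma \ref{buffer}, applied to the two arcs, gives
$F_{++}+F_{--}=F_{+-}+F_{-+}+O(1)$. So $F_{++}=F_{+-}+O(1)$, as claimed.

Inserting $\sum_iu_i\psi_i$ acts on $\mathsf L$ or on $\mathsf R$ as a fermionic
annihilation operator, of $\ell^2$ norm at most $C\|u\|_2$. The same is true for
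$v$. Both operators preserve the classes of sets $S$ that agree outside
$I\cup I'$. So the integral with both insertions is at most
\[
C\|u\|_2\|v\|_2\sum_{\text{classes}}\|\mathsf L\|_2\|\mathsf R\|_2
\le C\|u\|_2\|v\|_2\sum_S|\mathsf L(S)\mathsf R(S)| .
\]
The last step uses the claim. The final sum is the partition function.
\end{proof}

\paragraph{Effective kernels.}
Let $\chi$ be a cutoff that goes from $1$ to $0$ across $B_{3r}\setminus B_{2r}$, with
gradient $O(1/r)$. Let $\chi'$ do the same across $B_{5r}\setminus B_{4r}$. Since
$G[D,\chi]G=\chi G-G\chi$, we have $G(x,y)=\pm(G[D,\chi]G)(x,y)$ when $x,y$ lie on
opposite sides of the annulus. Let $\tilde A_f$ be the antisymmetric part of
\[
-[D,\chi]\,GA_fG\,[D,\chi'] .
\]
If the edges of $f$ are all on one side of $B_{6r}\setminus B_r$, then
$GA_fG=G\tilde A_fG$ at points on the other side. Lemma \ref{apriori}, applied to
$f$ and to $1$, gives $\|\tilde A_f\|_{\rm op}\le C/r$.

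\paragraph{The functionals.}
For affine solutions $p,q$ and an even local $f$, define
\[
\omega_f(p,q)=\av{\hat f\,\psi(D\chi p)\psi(D\chi'q)}
-\av{\hat f}\av{\psi(D\chi p)\psi(D\chi'q)} .
\]
Here $\psi(u)=\sum_iu_i\psi_i$, and the cutoffs equal $1$ near the support of $f$. We
have $GD\chi p=\chi p$ and $D\chi p=[D,\chi]p$. Hence, for Gaussian $f\in\cA(B_r)$,
\[
\omega_f(p,q)=\av f\,p^TA_fq=\av f\,p^T\tilde A_fq .
\]
Gaussian functions span $\cA(B_r)$. So $\omega_f$ is antisymmetric, independent of
the cutoffs and translation covariant. It vanishes on constants. It also vanishes
on $f-P_Bf$: if we cut along a cycle around the support and $B$, the inner
integral is zero for every $S$.

Set $\sa(f)=\omega_f(p_1,p_2)$ and
$\sfb(f)=(-\omega_f(p_2,p_3),\omega_f(p_1,p_3))$. By \eqref{shift}, they transform as
stated. Under $\tau_y$, the numbers $\omega_f(p_i,p_4)$, $i=1,2$, change by $\sa(f)$
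times a linear function of $y$. Subtracting that linear function of $\sfb(f)$ gives
the invariant pair $\sfc(f)$. Up to a nonzero factor, $\sa(\epsilon_e)$ is the
determinant of the values of $p_1,p_2$ on the two variables of $e$. It is nonzero by
the description of the constant solutions.

Finally,
$|\omega_f(p,q)|\le Cr^{-1}\av f\,\|p\|_{\ell^2(B_{6r})}\|q\|_{\ell^2(B_{6r})}$ for
Gaussian $f$. The indicator of any configuration of the $\epsilon_e$ in $B_r$ is a
limit of multiples of Gaussian functions. Summing over configurations gives the
bounds on $\sa,\sfb,\sfc$ for all $f\in\cA(B_r)$.

\paragraph{The expansion.}
We may assume that $\varepsilon=r/R$ is small. Let $f\in\cA(B_r)$ be Gaussian, and let
$g$ be a Gaussian function of the edges of $\partial B_R$. Define $\tilde A_g$ at
scale $\lfloor R/7\rfloor$. Then
\[
\Big(\frac{\av{fg}}{\av f\av g}\Big)^2=\det(1-A_fGA_gG)=\det(1-\mathsf K),
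\qquad\mathsf K=\tilde A_fG\tilde A_gG .
\]
Only entries $G(x,y)$ with $x\in B_{6r}$ and $|y|\asymp R$ occur in $\mathsf K$. In $x$
they solve the equation $Dp=0$. By \eqref{G}, their affine Taylor polynomial solves
this equation up to an error with coefficients $O(R^{-3})$. It is therefore within
$O(R^{-3})$, coefficient by coefficient, of an exact affine solution. Thus
\[
G(x,y)=\sum_{i=1}^4p_i(x)r_i(y)+O(r^2R^{-3}),
\]
with $r_1,r_2=O(R^{-1})$ and $r_3,r_4=O(R^{-2})$ independent of $r$. The terms with
$i\le2$, those with $i\ge3$, and the remainder have Hilbert--Schmidt norms $O(r)$,
$O(r\varepsilon)$ and $O(r\varepsilon^2)$.

It follows that $\mathsf K$ has trace norm $O(\varepsilon)$, and
\[
\frac{\av{fg}}{\av f\av g}=1-\tfrac12\tr\mathsf K
+\big(\tfrac18(\tr\mathsf K)^2-\tfrac14\tr\mathsf K^2\big)+O(\varepsilon^3).
\]
If only $i\le2$ is kept, $\mathsf K$ reduces to a product of two antisymmetric
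$2\times2$ matrices. Such a product is a multiple of the identity, so the bracket
vanishes. Restoring the other terms changes $\mathsf K$ by $O(\varepsilon^2)$ in trace
norm. Hence the bracket is $O(\varepsilon^3)$. Moreover
\[
\av f\tr\mathsf K=\sum_{i,j}\omega_f(p_i,p_j)\,r_i^T\tilde A_gr_j+O(\varepsilon^3\av f).
\]
The factor $r_i^T\tilde A_gr_j$ is $O(1/R)$ for $i,j\le2$. It is $O(1/R^2)$ if exactly
one index exceeds $2$. The terms with $i,j\ge3$ are $O(\varepsilon^3\av f)$. The
surviving terms are a linear combination of $\sa(f),\sfb(f),\sfc(f)$.

Let $g$ tend to a multiple of the indicator of a boundary condition, along a
subsequence on which the $r_i^T\tilde A_gr_j$ converge. This defines $h^a,h^b,h^c$ and
proves \eqref{ope} for Gaussian $f$, with error $C\varepsilon^3\av f$. The general case
follows by summing over indicators, as before. \qed

\section{Proof of Proposition \ref{odd}}\label{appB}

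We use the box crossing property and the resulting mixing property of the
critical FK measure $\phi$ \cite{DLM}. We also use Ginibre's comparison
\cite{Gin}: if $|J'_e|\le J_e$ for all $e$, then
\begin{equation}\label{gin}
|\av{\sigma_S}_{J'}|\le\av{\sigma_S}_J .
\end{equation}
Infinite couplings are allowed, as limits.

Consider $B_{16r}$ with free boundary conditions, where edges of $B_r$ may be deleted
or contracted. For odd sets $S\subset B_r$ and $S'\subset\partial B_{16r}$ we claim
that
\begin{equation}\label{factor}
\av{\sigma_S\sigma_{S'}}\asymp\phi(\mathcal F_S)\,\phi(\mathcal F'_{S'}).
\end{equation}
Here $\mathcal F_S$ is the event that, in the configuration restricted to $B_{4r}$,
every cluster with an odd number of points of $S$ reaches $\partial B_{4r}$. The
event $\mathcal F'_{S'}$ is defined in the same way outside $B_{6r}$.

Indeed, $\av{\sigma_S\sigma_{S'}}$ is the probability that every cluster contains an
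even number of points of $S\cup S'$. This event implies both $\mathcal F_S$ and
$\mathcal F'_{S'}$, so mixing gives the upper bound. Conversely, it is implied by these
two events together with two open circuits, in $B_{4r}\setminus B_{2r}$ and in
$B_{12r}\setminus B_{6r}$, connected to each other. All these events are increasing,
so the FKG inequality gives the lower bound. By mixing, $\phi(\mathcal F'_{S'})$ does
not depend on the edges of $B_r$, up to constants.

Let $\av\cdot_t$ be the free measure on $B_t$. For odd $S\subset\partial B_t$ put
\[
f_t(S)=\av{f\sigma_S}_t/\av{\sigma_0\sigma_S}_t .
\]
Condition on the $\epsilon_e$ in $B_r$. By \eqref{gin}, $|\av{f\sigma_S}_{16r}|$ is at
most $\|f\|$ times $\av{\sigma_0\sigma_S}$ in the graph with $B_r$ contracted. Since
$\phi(0\leftrightarrow\partial B_{4r})\ge cr^{-1/8}$, \eqref{factor} gives
$|f_{16r}|\le Cr^{1/8}\|f\|$.

For $t'>t$, the high temperature expansion of the edges outside $B_t$ shows that
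$f_{t'}(S')$ is an average of the values $f_t(S)$. The weights are proportional to
$\av{\sigma_0\sigma_S}_t\av{\sigma_S\sigma_{S'}}_{\rm annulus}$. For $t'=16t$, the
normalized weights for different $S'$ are comparable, by \eqref{factor}. Hence
$\osc f_{16t}\le(1-c)\osc f_t$. So $f_t$ converges to a constant $\sa_\sigma(f)$, with
\[
|f_t-\sa_\sigma(f)|\le Cr^{1/8}(r/t)^{c_0}\|f\| .
\]
This constant is unchanged by $P_{B_R}$, and $\sa_\sigma(\sigma_0)=1$.

It remains to treat $R\ge32r$. Take $t=\lfloor R/2\rfloor$. Let
$\av\cdot^\xi_{\rm out}$ be the measure on the edges of $B_R$ outside $B_t$, with spins
$\xi$ on $\partial B_R$. Then
\[
P_{B_R}f(\xi)=\frac{\sum_S\av{f\sigma_S}_t\av{\sigma_S}^\xi_{\rm out}}
{\sum_S\av{\sigma_S}_t\av{\sigma_S}^\xi_{\rm out}} .
\]
The denominator equals $2^{|\partial B_t|}\sum_\tau p_t(\tau)p^\xi_{\rm out}(\tau)$,
where $p_t$ and $p^\xi_{\rm out}$ are the two laws of the spins on $\partial B_t$. By
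Lemma \ref{buffer}, it is comparable to its value at $\xi=+$. Also
$|\av{\sigma_S}^\xi_{\rm out}|\le\av{\sigma_S}^+_{\rm out}$, by \eqref{gin}. Applying
the formula to $f-\sa_\sigma(f)\sigma_0$, we get
\[
\|P_{B_R}(f-\sa_\sigma(f)\sigma_0)\|\le C\max_S|f_t(S)-\sa_\sigma(f)|\;P_{B_R}\sigma_0(+).
\]
The last factor is $O(R^{-1/8})$. \qed

\section{Proof of Proposition \ref{edge}}\label{appC}

We may assume that $R/r$ is large. Conformal notions refer to the rectangular
embedding in which the critical lattice is isoradial. We first treat plus
boundary conditions. In that case we prove the bounds for the cross ratio
$\sD(z)=\sD(B(z,r),\partial B_R)$, for all $z\in\Lambda^c\cap B_{R/8}$. This is enough,
since $\Delta(z)\le C\sD(z)$.

Let $\mathcal H$ be the union of the frozen sites and of the edges between them. Each
component of $\mathcal H\cap B_R$ reaches $\partial B_R$. So the components of the open
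set
\[
\mathcal D=\operatorname{int}B_R\setminus(\mathcal H\cup B(z,r))
\]
are simply connected.

\paragraph{Reduction to a quadrilateral.}
Put plus spins on all of $\partial\mathcal D$. Let $f$ be the Boltzmann factor that turns
the unfrozen spins of $B(z,r)$ to minus. Let $g$ do the same for $\partial B_R$. Both
functions are decreasing. By Lemma \ref{buffer},
$\sD(z)\le2\Cov(f,g)/(\av f\av g)$.

Given the spins on $\partial B(z,2r)$, the conditional expectation of $f$ is a constant
times $\prod_if_i$. The product runs over the components $\mathcal U_i$ of the part of
$\mathcal D$ inside this box. Each $f_i$ is decreasing, and we normalize it to have
minimum $1$. By Lemma \ref{buffer}, $\prod_i\max f_i\le C$. Hence
$\sum_i\osc f_i\le C$, and $C\sum_if_i-\prod_if_i$ is decreasing. The FKG inequality
gives
\[
\Cov(f,g)/\av f\le C\sum_i\Cov(f_i,g).
\]

Fix $i$, and let $\mathcal U$ be the component of
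$\mathcal D\cap\operatorname{int}B_{R/2}$ that contains $\mathcal U_i$. It is bounded in
$\mathcal D$ by crosscuts $\gamma_j\subset\partial B_{R/2}$, which cut off disjoint
regions. Given the spins in $\overline{\mathcal U}$, the conditional expectation of $g$ is
a constant times $\prod_jg_j$, where $g_j$ depends on the spins on $\gamma_j$. The same
argument gives $\sum_j\osc g_j\le C$ and
\[
\Cov(f_i,g)/\av g\le C\sum_j\Cov(f_i,g_j).
\]

A single crosscut $\alpha\subset\partial B(z,2r)$ separates $\mathcal U_i$ from
$\gamma_j$. By the Markov property,
$\Cov(f_i,g_j)\le C\sD(\alpha,\gamma_j)\osc f_i\osc g_j$. Therefore
\begin{equation}\label{reduce}
\sD(z)\le C\max\sD(\alpha,\gamma),
\end{equation}
where the maximum runs over all these pairs of crosscuts. The cross ratio
$\sD(\alpha,\gamma)$ is computed in the quadrilateral $\cQ$ between them, whose lateral
sides carry plus spins.

\paragraph{The estimate in a quadrilateral.}
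Let $\cL$ be the extremal distance between $\alpha$ and $\gamma$ in $\cQ$. We claim that
\begin{equation}\label{quad}
\sD(\alpha,\gamma)\le Ce^{-2\pi\cL}+o(1).
\end{equation}

For boundary edges $x,y$ of a lattice polygon, let $Y_{xy}$ be the partition function
with boundary spins that change sign at $x$ and $y$, divided by the one with plus
boundary spins. These are boundary spin correlations of the dual model. Let
$a,b,c,e$ be the corners in cyclic order, so that the two ends are $[ab]$ and $[ce]$.
The Pfaffian identity $Y_{abce}=Y_{ab}Y_{ce}-Y_{ac}Y_{be}+Y_{ae}Y_{bc}$ \cite{GBK} and
Lemma \ref{buffer} give
\begin{equation}\label{pf}
\sD(\alpha,\gamma)\le2\Big(\frac{Y_{abce}}{Y_{ab}Y_{ce}}-1\Big)
=2\,\frac{Y_{ae}Y_{bc}-Y_{ac}Y_{be}}{Y_{ab}Y_{ce}} .
\end{equation}

We use the following consequence of \cite[Theorem 5.6 and Corollary 5.7]{CS}.
Suppose that polygons converge in the Carath\'eodory sense, and that four boundary
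edges converge to distinct points near which the boundary is straight. Then
$Y_{xy}Y_{x'y'}/(Y_{xy'}Y_{x'y})$ converges to the same expression with $Y_{xy}$
replaced by $|\hat x-\hat y|^{-1}$. The hat denotes the image under a conformal map to
the disc. With this replacement and Ptolemy's identity, the last fraction in
\eqref{pf} becomes
\begin{equation}\label{ptolemy}
\frac{|\hat a-\hat b|^2|\hat c-\hat e|^2}
{|\hat a-\hat e||\hat b-\hat c||\hat a-\hat c||\hat b-\hat e|}\le Ce^{-2\pi\cL}.
\end{equation}
Our corners are not straight, so an approximation is needed.

Suppose that \eqref{quad} fails by a fixed amount along a sequence with
$r\to\infty$. Measure lengths in units of $r$, so that the $\cQ$ are uniformly bounded.
A curve of small diameter joining the lateral sides would be far from $\alpha$ or from
$\gamma$. By Lemma \ref{buffer} it would make $\sD(\alpha,\gamma)$ small. So there is no
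such curve, and $\cL$ is bounded.

Let $\varphi$ map $(0,\cL)\times(0,1)$ conformally onto $\cQ$, and pass to a subsequence
on which $\cL$ and $\varphi$ converge. Fix a small $t>0$. By the length--area inequality,
there is $x\in(1,2)$ such that the images of $\{x\}\times(0,ct^2)$ and of
$\{x\}\times(1-ct^2,1)$ have length at most $t$. The limit of $\varphi$ is not constant,
since otherwise the image of $\{x\}\times(0,1)$ would be a short curve joining the
lateral sides.

We can therefore find a lattice crosscut near this image that consists of a fixed
polygonal line, compactly contained in the limit domain, and two end pieces of
diameter $O(t)$. Do the same near $x=\cL-1$. The two new crosscuts bound a
quadrilateral of extremal length at least $\cL-6$. Its cross ratio is at least
$\sD(\alpha,\gamma)$. We apply \eqref{pf} to this quadrilateral.

Next to each corner, say $a$, there is now a straight boundary point $a'$ such that
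the arc $[aa']$ has diameter $O(t)$. For two other marked points $x,y$, the quantity
$Y_{ax}Y_{a'y}/(Y_{a'x}Y_{ay})$ is the ratio associated with flipping the arcs $[aa']$
and $[xy]$. Consider the component of the quadrilateral in $B(a,\sqrt t)$ that is
adjacent to $[aa']$. By Beurling's estimate it has small conformal diameter, so it
does not touch $[xy]$. Lemma \ref{buffer} shows that the ratio is $1+O(t^{c_0/2})$.

We may thus move the four corners to straight points, one at a time, and then apply
\eqref{ptolemy}. Letting $r\to\infty$ and then $t\to0$ gives a contradiction. This
proves \eqref{quad}.

\paragraph{Summation along the boundary.}
Let $\omega(z)$ be the largest value of $e^{-\pi\cL}$ over the quadrilaterals in
\eqref{reduce}. So far we have shown that $\sD(z)\le C\omega(z)^2+o(1)$. Every curve from
$\alpha$ to $\gamma$ crosses an annulus of radii $Cr$ and $cR$. Hence
$\omega(z)\le C(r/R)^{1/2}$, which gives the bound on a single $\sD(z)$.

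For a straight boundary the annulus is a half annulus, so $\omega(z)\le Cr/R$. Only
points $z$ within distance $r$ of the boundary contribute, and there are $O(R/r)$ of
them. This settles the straight case.

In general it remains to prove that $\sum_{z\in\mathcal Z}\omega(z)\le C$. Let $u$ be the
harmonic measure of $\partial B_{R/2}$ in $B_{R/2}\setminus\mathcal H$, extended by zero to
$\mathcal H$. It is subharmonic, with $0\le u\le1$. So its Riesz measure $\nu$ satisfies
$\nu(B_{R/4})\le C$.

From the point $\varphi(1,\frac12)$, the harmonic measure in $\cQ$ of $\alpha$ is at least
$c$, and that of $\gamma$ is at least $ce^{-\pi\cL}$. By Beurling's estimate, this point
is within distance $Cr$ of $z$. Hence $\omega(z)\le C\sup_{B(z,Cr)}u$.

Let $\bar u(t)$ be the mean of $u$ on the circle of radius $t$ around $z$. By
subharmonicity, $\sup u$ on the disc of radius $t$ is at most $C\bar u(2t)$. Together
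with Beurling's estimate, this gives $\bar u(t)\le\frac12\bar u(C_1t)$ for a large
constant $C_1$. By Jensen's formula,
\[
\bar u(C_1t)\le2\big(\bar u(C_1t)-\bar u(t)\big)\le C\nu(B(z,Ct)).
\]
Thus $\omega(z)\le C\nu(B(z,Cr))$. These boxes have bounded overlap, and the sum is
bounded. The argument works equally for $cr$-separated sets.

\paragraph{Free boundary conditions.}
Let $\av\cdot$ now be the free measure on $\Lambda\cap B_R$. Let $g$ be the indicator of a
configuration of the $\epsilon_e$ on $\partial B_R$. At this configuration,
$P_{B_R}f=\av{fg}/\av g$. Split the edges into an inner part, in $B(z,2r)$, an outer
part, not in $B_{R/2}$, and a middle part. The high temperature expansion gives
\[
\Cov(f,g)=\Cov_{\mathbb E}(\tilde f,\tilde g),\qquad
\tilde f=\frac{\av{f\sigma_S}_{\rm in}}{\av{\sigma_S}_{\rm in}},\qquad
\tilde g=\frac{\av{g\sigma_{S'}}_{\rm out}}{\av{\sigma_{S'}}_{\rm out}} .
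\]
Here $\mathbb E$ is the law of the high temperature contours. The sets $S$ and $S'$
consist of the odd vertices of the inner and outer parts of the contours.

All holes that meet $B_R$ reach $\partial B_R$. So $\mathbb E$ is the law of the domain
walls of the dual critical model, with plus spins on the plaquettes that are not
contained in $\Lambda\cap B_R$. These plaquettes form a connected set.

Condition on the $\epsilon_e$ in $B(z,r)$ and use \eqref{gin}. This gives
$|\tilde f|\le\|f\|\av{\sigma_S}^{\rm w}_{\rm in}/\av{\sigma_S}_{\rm in}$, where w means
that the edges in $B(z,r)$ are contracted. In terms of contours, this ratio equals
$\mathbb E[W\mid S]/\mathbb E[W\mid\emptyset]$. Here $W$ is the product of
$1/\tanh K_e$ over the contour edges in $B(z,r)$. It is a positive function of the dual
spins in $B(z,r+1)$. Every $S$ that occurs is produced by a boundary condition for the
dual spins along $\partial B(z,2r)$, with the same frozen plus spins inside. By Lemma
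\ref{buffer} for the dual model, the ratio is bounded. So $|\tilde f|\le C\|f\|$.

In the same way $|\tilde g|\le C\av g_{\rm out}$. Also $\av g_{\rm out}\le C\av g$, by
Lemma \ref{buffer}. The function $\tilde f$ depends on the dual spins in $B(z,3r)$, and
$\tilde g$ on those outside $B_{R/3}$. Hence $|P_{B_R}f-\av f|\le C\sD^{\rm dual}(z)\|f\|$,
where $\sD^{\rm dual}$ is the cross ratio of the dual model for the radii $3r$ and $R/3$.
The bounds proved for plus boundary conditions complete the proof. \qed

\section{Proof of Proposition \ref{torus}}\label{appD}

Put $S_i=\sinh2K_i$ and $C_i=\cosh2K_i$. The exact solution on a torus \cite{NO,KSW}
gives four combinations $\mathcal Z_\alpha=\sum_h\pm Z_h$, with an invertible matrix of
signs, such that
\[
\mathcal Z_\alpha^2=\text{const}\prod_{k\in\mathcal D_\alpha}\mathsf P(k),\qquad
\mathsf P(k)=C_1C_2C_3+S_1S_2S_3-\sum_iS_i\cos(k\cdot v_i).
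\]
The constant does not depend on $\alpha$. The sets $\mathcal D_\alpha$ are the four sets of
periodic or antiperiodic momenta, and only $\mathcal D_1$ contains $0$. Since
$\det Q=S_1S_2+S_2S_3+S_3S_1$, we have
\[
\mathsf P(k)=\frac{\mu^2}{C_1C_2C_3+S_1+S_2+S_3-S_1S_2S_3}+\tfrac12k^TQk+O(|k|^4).
\]

Take $(N\mu,\hat Q)$ in a small complex neighborhood of $(0,Q(\bK^0))$. Then
$\Re\mathsf P(k)\ge c|k|^2$ for $|k|\ge c/N$. For $\alpha=2,4$,
\[
\log\frac{\mathcal Z_\alpha^2}{\mathcal Z_3^2}
=-\int_0^\infty\Big(\sum_{k\in\mathcal D_\alpha}-\sum_{k\in\mathcal D_3}\Big)
e^{-t\mathsf P(k)}\,\frac{dt}t .
\]
For $t\ge N^2$, the difference of the sums is $O(e^{-ct/N^2})$. For $t\le N^2$, Poisson
summation bounds it by $CN^2\sum_{y\in N\Gamma\setminus0}|p_t(y)|$, where $p_t$ is the
Fourier transform of $e^{-t\mathsf P}$. Four integrations by parts give
$|p_t(y)|\le Ct|y|^{-4}$. So the difference is $O(t/N^2)$.

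Rescale $t$ by $N^2$. By dominated convergence, the integral is uniformly bounded and
converges. The same holds for $\alpha=1$, after the factor $\mathsf P(0)$ is replaced by
$N^{-2}$. Thus, up to signs, $\rho_N$ converges together with its derivatives. Its first
component is $N\mu$ times a function with a nonzero limit. This proves item 1; the
bound on $Z_h$ follows by inverting the matrix of signs.

For real critical $\bK$, the limiting integrals are logarithms of ratios of Laplacian
determinants on the torus $\mathbb R^2/Q^{-1/2}\Gamma$. Let $\tau$ be the modulus of this
torus. By Kronecker's limit formula, the moduli of the last two components of $\rho_N$
tend to
\[
|\vartheta_2(\tau)/\vartheta_3(\tau)|=|\boldsymbol\lambda(\tau)|^{1/4},\qquad
|\vartheta_4(\tau)/\vartheta_3(\tau)|=|1-\boldsymbol\lambda(\tau)|^{1/4},
\]
where $\boldsymbol\lambda$ is the modular lambda function. The maps $Q\mapsto\tau$ and
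$\tau\mapsto\boldsymbol\lambda$ are local diffeomorphisms. So is
$\boldsymbol\lambda\mapsto(|\boldsymbol\lambda|,|1-\boldsymbol\lambda|)$, away from the real
axis. The moduli of the sublattices $\Gamma$ are dense, so we can choose $\Gamma$ with
$\boldsymbol\lambda$ not real at $\bK^0$. This gives item 3.

The limiting Jacobian in the variables $(N\mu,\hat Q)$ is block triangular, with
invertible diagonal blocks. This gives item 2. \qed

\end{document}
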